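\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\W}{\mathbb W}
\newcommand{\mfa}{\mathfrak a}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\z}{\mathfrak z}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\HH}{\mathrm H}
\newcommand{\Hw}{\mathrm H_{\omega}}
\newcommand{\Hn}{\mathrm H_{\mathrm{nilp}}}
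\newcommand{\DRep}{\mathrm{DRep}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Dist}{Dist}

\title{The Derived Harish-Chandra Isomorphism\\ in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The derived Harish-Chandra conjecture of Berest, Felder, Patotski, Ramadoss and
Willwacher expresses the invariant functions on the derived scheme of commuting pairs
in a reductive Lie algebra $\g$ in terms of a Cartan subalgebra. Its literal analogue
for triples is false. We prove an isomorphism for triples in which functions are
replaced by sections of the dualizing complex, a change that has no effect for pairs.
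The Cartan term is then joined by one further term for each nonzero nilpotent orbit.
The theorem holds for every $\g$ and for the derived representation scheme of every
three-dimensional unimodular Lie algebra. As an application, we compute the cohomology
of the dualizing complex on the derived stack of $G$-local systems on the three-torus,
for every connected reductive group $G$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Motivation}

Let $G$ be a connected complex reductive group with Lie algebra $\g$, Cartan subalgebra
$\h$ and Weyl group $\W$. The homomorphisms from a Lie algebra $\mfa$ to $\g$ are the
points of a derived affine scheme $\DRep_\g(\mfa)$. The homology $\HH_\bullet(\mfa,\g)$
of its coordinate ring is called representation homology. In \cite{BFPRW1,BFPRW2},
Berest, Felder, Patotski, Ramadoss and Willwacher study it by means of the
\emph{derived Harish-Chandra homomorphism}
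\begin{equation}\label{HC}
\Phi_\g(\mfa):\ \HH_\bullet(\mfa,\g)^G\to\HH_\bullet(\mfa,\h)^{\W},
\end{equation}
and in \cite{BFPRW2} they use Chern-Simons forms to evaluate \eqref{HC} on higher
characters for abelian $\mfa$ of any dimension.

For $\mfa=\C$, the map \eqref{HC} is Chevalley's isomorphism. For $\mfa=\C^2$, it is
conjectured in \cite{BFPRW1} to be an isomorphism. The two-dimensional theory has since
advanced considerably. Li, Nadler and Yun \cite{LNY} deduce the group version of the
conjecture \cite{BRY} from a universal form of Bezrukavnikov's equivalence, and
Sempliner and Yang \cite{SY} prove that the commuting scheme is normal and
Cohen-Macaulay. For $\mfa=\C^3$, however, \eqref{HC} is not surjective (see
Section~\ref{model}), and it has a kernel already for $\g=\sll_2$, where it kills the
`black hole' classes of \cite{CL,CKLLP}; see also \cite{Ch}.

The purpose of this paper is to find the form that the Harish-Chandra isomorphism takes
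in dimension three. Let $\omega$ be the dualizing complex of the quotient stack, and put
\[
\Hw^\bullet(\mfa,\g):=\HH^\bullet\big([\DRep_\g(\mfa)/G],\,\omega\big).
\]
For $\mfa=\C$ and $\mfa=\C^2$ we have $\omega\cong\cO$, so that
$\Hw^{-\bullet}(\mfa,\g)=\HH_\bullet(\mfa,\g)^G$. Chevalley's theorem and the conjecture
of \cite{BFPRW1} are therefore statements about $\Hw$ as well. In dimension three, the
two invariants differ, and we show that $\Hw$ can be computed completely.

For a homomorphism $\rho:\sll_2\to\g$, let $G_\rho\subset G$ be its centralizer,
$\ft_\rho$ a Cartan subalgebra of $\g_\rho=\mathrm{Lie}\,G_\rho$, and $\W_\rho$ the
finite group by which the normalizer of $\ft_\rho$ in $G_\rho$ acts on $\ft_\rho$.
The conjugacy classes $[\rho]$ correspond to the nilpotent orbits of $\g$, and
$(\ft_0,\W_0)=(\h,\W)$.

\begin{theorem}\label{thA}
For every three-dimensional unimodular Lie algebra $\mfa$ and every reductive $\g$,
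there is an isomorphism of graded vector spaces
\begin{equation}\label{main}
\Hw^\bullet(\mfa,\g)\ \cong\ \bigoplus_{[\rho]}\ \Hw^\bullet(\mfa,\ft_\rho)^{\W_\rho}.
\end{equation}
If $\mfa$ is abelian, then
$\Hw^\bullet(\mfa,\ft)=\Omega^\bullet(\ft^3)\otimes\cO(\ft)\,[2\dim\ft]$, with
$\ft^*\subset\cO(\ft)$ in degree $2$. In this case, both sides of \eqref{main} are
naturally $\SL_4$-equivariant modules over $\cO(\g^4)^G$, and \eqref{main} is an
isomorphism of such modules.
\end{theorem}

To relate this to \eqref{HC}, we use the action of the algebra $I(\g)=\cO(\g)^G$ by
cohomological operators. Let $\Hn^\bullet(\mfa,\g)$ be the version of $\Hw$ with
supports at the origin of $\mathrm{Spec}\,I(\g)$ (see Section~\ref{nilp}). This support
condition is modelled on the nilpotent singular support of \cite{AG}. There is a natural
map $\HH_{-\bullet}(\mfa,\g)^G\to\Hn^\bullet(\mfa,\g)$, which is an isomorphism when
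$\g$ is abelian.

\begin{theorem}\label{thB}
For $\mfa=\C^3$, there is an isomorphism of graded $\cO(\g^3)^G$-modules
\[
\Hn^{\bullet}(\mfa,\g)\ \cong\ \bigoplus_{[\rho]}\ \HH_{-\bullet}(\mfa,\ft_\rho)^{\W_\rho}
\]
under which the component $\rho=0$ of the natural map from $\HH_{-\bullet}(\mfa,\g)^G$
is $\Phi_\g(\mfa)$.
\end{theorem}

Thus $\Phi_\g(\mfa)$ extends to a split surjection with a known kernel. We do not
determine the kernel or the image of $\Phi_\g(\mfa)$ itself.

Our last result is the counterpart, for the three-torus $T^3$, of the formula of
\cite{LNY} for $T^2$. Let $\Loc_G(T^3)$ be the derived stack of $G$-local systems. It is
the loop stack of $\Loc_G(T^2)$, so the sections of its dualizing complex compute the
Hochschild homology of coherent sheaves on $\Loc_G(T^2)$ \cite{BN}. For a Levi subgroup
$L$, let $\z_L$ be the center of its Lie algebra $\fl$, and let $\W_L=N_G(L)/L$. Consider
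the pairs $(s,\rho)$, where $s$ is a commuting triple of semisimple elements of $L$,
the homomorphism $\rho:\sll_2\to\fl$ commutes with $s$, and the centralizer of
$(s,\rho)$ in $\fl$ is $\z_L$. These are the analogues of discrete Arthur parameters.
Their $L$-conjugacy classes form a smooth affine variety $\cA_L$, which is a finite
disjoint union of torsors under tori of dimension $3\dim\z_L$.

\begin{theorem}\label{thC}
There is an isomorphism of graded modules over $\cO(\Hom(\Z^3,G))^G$,
\[
\HH^\bullet(\Loc_G(T^3),\omega)\ \cong\ \bigoplus_{[L]}\
\big(\Omega^\bullet(\cA_L)\otimes\cO(\z_L)\big)^{\W_L}\,[2\dim\z_L],
\]
where the sum runs over the conjugacy classes of Levi subgroups.
\end{theorem}

Several earlier ideas enter the proofs. Decompositions indexed by Levi subgroups are
known for the \emph{vanishing cycle} cohomology of such stacks, under the name of
cohomological integrality \cite{DM,Da,BDIKP,HK}; see \cite{Ka} for $T^3$. Our theorems
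concern coherent cohomology and do not use these results. We do borrow from that subject
the parabolic induction, which goes back to \cite{KoS}, and the approximation of a
quotient map by projective maps. Our use of Hodge modules is in the spirit of the
Barannikov-Kontsevich theorem and of \cite{SS,PS}. The action of $\SL_4$ comes from a
spinor complex of the kind attached to Calabi-Yau fourfolds in \cite{OT}.

The shape of the answer was anticipated in physics. By adding a mass term, Kac and Smilga
\cite{KS} predicted that distinguished nilpotent orbits count the ground states of
maximally supersymmetric Yang-Mills quantum mechanics; see \cite{LY,HW} for related
predictions, \cite{HP} for twists of this model, and \cite{OA} for the analytic problem
for $\mathrm{SU}(N)$. In our language, the mass term deforms $\C^3$ to $\sll_2$. The main
difficulty is to prove that no cuspidal class is lost in this deformation.

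The paper is organized as follows. In Section~\ref{S2}, we compute $\omega$ in terms of
the Chern-Simons functional, construct the action of $\SL_4$, and treat the case
$\mfa=\sll_2$. In Section~\ref{S3}, we reduce the abelian case to a finite-dimensional
space of cuspidal classes. In Section~\ref{S4}, we determine that space and prove
Theorems~\ref{thA} and~\ref{thB}. Theorem~\ref{thC} is proved in Section~\ref{S5}. The
one step that needs Hodge theory is carried out in Appendix~\ref{App}.

\subsection*{Notation}
We work over $\C$, and complexes are cohomologically graded. We put $D=\dim\g$ and fix a
nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\g$. Subalgebras carry the
restricted form, and automorphisms are assumed to preserve it. Levi subgroups are those
of parabolic subgroups, $G$ included. We write $\fl=\z_L\oplus\fl'$, where
$\fl'=[\fl,\fl]$, and $k_L=\dim\z_L$. For semisimple $\g$, we denote by $\Dist(\g)$ the set
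of classes $[\rho]$ with $\g_\rho=0$, that is, the set of distinguished nilpotent orbits.
The zero module counts as Cohen-Macaulay of every dimension.

\section{The Chern-Simons complex}\label{S2}

\subsection{Derived representation schemes}\label{model}
Choose a basis of $\mfa$ and write $[e_j,e_k]=\sum_l m_{il}e_l$, where $(i,j,k)$ is a
cyclic permutation of $(1,2,3)$. Unimodularity means that $(m_{il})$ is symmetric.
A point $x\in\g^3$ defines a connection $\sum e_i^*\otimes x_i$ on the
Chevalley-Eilenberg algebra of $\mfa$. Up to a constant, its Chern-Simons form is the
function
\[
W_\mfa=W+f,\qquad W=\langle x_1,[x_2,x_3]\rangle,\qquad
f=-\tfrac12\sum m_{il}\langle x_i,x_l\rangle .
\]
By \cite{BFPRW1} (see also \cite[Theorem~3.1]{BFPRW2}), $\DRep_\g(\mfa)$ is represented by
the commutative DG algebra $R$ freely generated by the coordinates of $\g$-valued variables
$x_i$, $\xi_i$, $\tau$ of degrees $0,-1,-2$, with
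\[
d\xi_i=\partial W_\mfa/\partial x_i,\qquad d\tau=\sum\,[x_i,\xi_i].
\]
We note in passing that, for $\mfa=\C^3$ and $\g\ne0$ semisimple, the class
$\sum\langle x_i,\xi_i\rangle\in\HH_1(\mfa,\h)^\W$ is not in the image of \eqref{HC}.
Indeed, its only invariant bilinear extension to $\g$ has differential $3W\neq0$.

Let $\phi$ be another $\g$-valued variable, with coordinates of degree $2$, and let
$\iota_\phi$ be the contraction with the vector field $x\mapsto([\phi,x_i])_i$ on $\g^3$.
We define
\[
\cM_\g:=\Omega^\bullet(\g^3)\otimes\cO(\g),\qquad K_\g:=\cM_\g^G\,[2D],\qquad
Q_t:=d(W+tf)\wedge{}+\iota_\phi .
\]
Since $W+tf$ is invariant, $Q_t^2=0$. Unless stated otherwise, $\cM_\g$ and $K_\g$ carry
the differential $Q_0$, and we write $\Hw(\g)$ for the cohomology of $K_\g$. The complex
$K_\g\otimes\C[t]$ with differential $Q_t$ is denoted by $K_{\g,t}$.

\begin{lemma}\label{omega}
$\Hw^\bullet(\mfa,\g)=\HH^\bullet(K_\g,Q_1)$, compatibly with automorphisms of $\g$.
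In particular, $\Hw(\C^3,\g)=\Hw(\g)$.
\end{lemma}

\begin{proof}
Each term of $R$ is a finite free $\cO(\g^3)$-module, so the dualizing complex of $R$ is
$\Hom_{\cO(\g^3)}(R,\Omega^{3D})[3D]$. Passing to the stack multiplies it by
$\det\g\,[-D]$. The determinants combine to $(\det\g^*)^{\otimes2}$, which is
trivialized by the form. The form also identifies $\Hom_{\cO(\g^3)}(R,\cO(\g^3))$ with
$\cM_\g$, the variables $dx_i$ and $\pm\phi$ being dual to $\xi_i$ and $\tau$. The two parts
of the differential of $R$ become $dW_\mfa\wedge$ and $\iota_\phi$.
\end{proof}

\subsection{A hidden symmetry}
Put $x_4=\phi$ and $\cR=\cO(\g^4)^G$. Then $\cM_\g=\cO(\g^4)\otimes S_\g$, where
$S_\g=\wedge(\g^3)^*$. In particular, $\Hw(\g)$ is a finite $\cR$-module.

\begin{lemma}\label{spin}
The action of $\SL_4$ on $\g^4$ lifts to an action on $\cM_\g$ that commutes with $Q_0$
and with the automorphisms of $\g$. The cohomology of $\cM_\g$ is supported on commuting
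quadruples, and $\Hw(\g)$ is supported on the image of $\h^4$ in $\g^4\git G$.
\end{lemma}

\begin{proof}
The space $E=\g\otimes\wedge^2\C^4$ has a quadratic form given by $\langle\,,\rangle$ and
the wedge product. Its components with indices $(4,i)$, and those with indices $(j,k)$
for $j,k\le3$, span complementary isotropic subspaces. This identifies $E$ with
$\g^3\oplus(\g^3)^*$ and $S_\g$ with the spinor module of $E$. With a suitable choice of
signs, $Q_0$ is the Clifford multiplication by the curvature $F=([x_a,x_b])_{a,b}$.
The map $F:\g^4\to E$ is $\SL_4$-equivariant, and $\SL_4\to\mathrm{SO}(E)$ lifts to
$\mathrm{Spin}(E)$. The Lie algebra $\sll_4$ acts on $S_\g$ by elements of the Clifford
algebra fixed by $\mathrm O(\g)$. This proves the first claim.

The Clifford multiplication by $e\in E$ is a null-homotopy for the multiplication by the
function $(e,F)$. This proves the second claim. The third follows because the semisimple
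parts of commuting elements lie in a common Cartan subalgebra.
\end{proof}

The action of $\SL_4$ does not preserve the cohomological degree. It does preserve the
polynomial degree in $x_1,\dots,x_4$, which is also a grading on $\Hw(\g)$. We call
\emph{weight} the grading defined by the one-parameter subgroup of $\SL_4$ for which the
coordinates of $x_1,x_2,x_3$ have weight $1$ and those of $\phi$ have weight $-3$.
Constant $p$-forms then have weight $3D-2p$. Hence an element of $K_\g^c$ of polynomial
degree $N$ has
\begin{equation}\label{weight}
\text{weight}\ =\ N-2c-D .
\end{equation}
If $t$ is given weight $1$, then $Q_t$ preserves weights, and in each cohomological degree
the weights of $K_{\g,t}$ are bounded below.

For semisimple $\g$, let $B_\g$ be the largest $\cR$-submodule of finite length in
$\Hw(\g)$. We call its elements \emph{cuspidal}. It is stable under $\SL_4$ and under
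automorphisms, and it inherits all the gradings.

\begin{lemma}\label{trivial}
If $B_\g$ is concentrated in degree $0$, then $\SL_4$ acts trivially on $B_\g$, and the
augmentation ideal of $\cR$ acts by zero.
\end{lemma}

\begin{proof}
The part of $B_\g$ of polynomial degree $N$ is a representation of $\SL_4$. By
\eqref{weight}, a nontrivial one-parameter subgroup acts on it by scalars, with weight
$N-D$. So this representation is trivial, and it vanishes unless $N=D$.
\end{proof}

\subsection{The case of $\sll_2$}
\begin{lemma}\label{sl2}
The isomorphism \eqref{main} holds for $\mfa=\sll_2$. The term of $\rho$ is
finite-dimensional in each degree and vanishes in degrees less than $\dim\g_\rho$. If $\g$
is semisimple, then $\Hw^0(\sll_2,\g)\cong\C[\Dist(\g)]$, compatibly with automorphisms.
\end{lemma}

\begin{proof}
By Whitehead's lemma, the critical scheme of $W_{\sll_2}$ is a finite disjoint union of
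reduced closed orbits $O=G/G_\rho$. Thus $W_{\sll_2}$ is a Morse-Bott function. Along $O$,
the cohomology of $(\Omega^\bullet,dW_{\sll_2}\wedge)$ is
$\Omega_O^\bullet\otimes\det N_O^*\,[-\mathrm{codim}\,O]$, where $N_O$ is the normal bundle.
Here $\mathrm{codim}\,O=2D+\dim\g_\rho$, and the fiber of $\det N_O^*$ is the sign character
$\det\g_\rho$ of the stabilizer of $\rho$, either in $G$ or in the automorphism group. The
operator $\iota_\phi$ induces the Koszul differential on
$\wedge(\g/\g_\rho)^*\otimes\cO(\g)$. Hence, in the spectral sequence of the filtration by
degree in $\phi$, the orbit $O$ contributes
\begin{equation}\label{orbit}
(\cO(\g_\rho)\otimes\det\g_\rho)^{G_\rho}\,[-\dim\g_\rho].
\end{equation}
There are no further differentials, since \eqref{orbit} lies in degrees of one parity and
different orbits lie over different points of $\g^3\git G$.

Now restrict to $\ft_\rho$ and multiply by the product of the positive roots of $\g_\rho$.
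The normalizer of $\ft_\rho$ in $G_\rho$ acts on this product by $\det(\g_\rho/\ft_\rho)$.
By Chevalley's theorem, \eqref{orbit} is thereby identified with
$(\cO(\ft_\rho)\otimes\det\ft_\rho)^{\W_\rho}[-\dim\ft_\rho]$. By \eqref{orbit} applied to
$\ft_\rho$, this is $\Hw(\sll_2,\ft_\rho)^{\W_\rho}$.
\end{proof}

\section{Restriction and induction}\label{S3}

Fix a parabolic subgroup $P$ with Levi factor $L$. Write $\fp=\fl\oplus\fn$ and
$n=\dim\fn$. For $\phi\in\fl$, put
\[
\epsilon(\phi)=\det(\ad\phi\,|\,\g/\fp),\qquad
\delta_L(\phi)=\det(\ad\phi\,|\,\g/\fl)=\pm\,\epsilon(\phi)^2 .
\]
Let $\fl^\circ=\{\delta_L\ne0\}$ and $I^\circ=I(\fl)[\delta_L^{-1}]$. We use the standard
facts that $I(\g)\to I^\circ$ is \'etale and that the base change of $\g$ along this map is
$G\times^L\fl^\circ$. The algebras $I(\g)$ and $I(\fl)$ always act through the variable $\phi$.

\subsection{Restriction}
Restricting forms to $\fl^3$ and $\phi$ to $\fl$, we get an $\cR$-linear map
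$\res_L:\Hw(\g)\to\Hw(\fl)$ of degree $4n$. Its image is fixed by $\W_L$.

\begin{lemma}\label{loc}
The map $\res_L$ induces an isomorphism
$\Hw(\g)\otimes_{I(\g)}I^\circ\cong\Hw(\fl)[\delta_L^{-1}]$.
\end{lemma}

\begin{proof}
The left-hand side is the cohomology of $(\Omega^\bullet(\g^3)\otimes\cO(\fl^\circ))^L$.
For $\phi\in\fl^\circ$, the operator $\ad\phi$ is invertible on $\fl^\perp$. Hence
$(\Omega^\bullet((\fl^\perp)^3)\otimes\cO(\fl^\circ),\iota_\phi)$ is a Koszul resolution of
$\cO(\fl^\circ)$, and the restriction from $\g^3$ to $\fl^3$ is a quasi-isomorphism for
$\iota_\phi$. Now filter by the sum of the form degree and the polynomial degree in $\phi$.
This sum is preserved by $\iota_\phi$ and raised by $dW\wedge$, and it takes finitely many
values in each cohomological degree. So the restriction is a quasi-isomorphism for $Q_0$.
\end{proof}

The same argument applies to the restriction from $\fp^3\times\fl^\circ$ to
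$\fl^3\times\fl^\circ$.

\subsection{Induction}
We regard $\cM_\g$ as a $2$-periodic complex of vector bundles on $\g^4$, its grading being
recorded by an action of $\mathbb G_m$. Consider the projective morphism
\[
p:\ X:=G\times^P\fp^4\to\g^4
\]
of relative dimension $-3n$. Let $\cM'$ be the complex on $X$ induced by the pullback of
$\cM_\fl$ along $\fp^4\to\fl^4$. Let $y_1,\dots,y_{3n}$ be linear coordinates on
$(\g/\fp)^3$, and put $\nu=dy_1\cdots dy_{3n}$. The relative canonical bundle $\omega_p$ is
induced by the character $\det(\g/\fp)^{\otimes3}$ of $P$, which is dual to $\C\nu$.

The restriction of $W+tf$ to $\fp^3$ is pulled back from $\fl^3$, and $\iota_\phi\nu=0$ on
$\fp^4$. Therefore $\alpha\mapsto\alpha\wedge\nu$ is a well-defined $G$-equivariant map
$\cM'\to p^*\cM_\g\otimes\omega_p$ commuting with $Q_t$. Using the projection formula and
Grothendieck's trace $Rp_*\omega_p\to\cO[3n]$, we obtain (omitting shifts) the morphism
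\[
\Ind_L:\ K_\fl\to R\Gamma(X,\cM')^G\to R\Gamma(X,p^*\cM_\g\otimes\omega_p)^G\to K_\g
\]
in the derived category. It is $\cR$-linear, and the same construction over $\C[t]$ extends
it to a morphism $K_{\fl,t}\to K_{\g,t}$. The form $\nu$ and the trace each raise the degree
by $3n$, while the generator of $\omega_p$ has degree $2\dim\fp-2D=-2n$. Since
$4n=2D-2\dim\fl$, the morphism $\Ind_L$ has degree $0$.

At $t=0$, it is also $\SL_4$-equivariant. Indeed, $S_\fl\wedge\nu$ is the annihilator in
$S_\g$ of the $\SL_4$-stable isotropic subspace $\fn\otimes\wedge^2\C^4$. Its identification
with $S_\fl$ is an isomorphism of simple modules over the Clifford algebra of
$\fl\otimes\wedge^2\C^4$. It is thus equivariant up to a character of $\SL_4$, and there are
no nontrivial characters. In particular, $\Ind_L$ preserves weights, and so does its
extension over $\C[t]$.

Since $I(\g)\to I^\circ$ is \'etale, the diagonal is open and closed in
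$\mathrm{Spec}\,(I(\fl)\otimes_{I(\g)}I^\circ)$. It cuts out a direct summand
$\Hw(\fl)[\delta_L^{-1}]$ of $\Hw(\fl)\otimes_{I(\g)}I^\circ$, which we call the
\emph{diagonal summand}.

\begin{lemma}\label{euler}
On the diagonal summand, the map
\[
\Hw(\fl)\otimes_{I(\g)}I^\circ\xrightarrow{\ \Ind_L\ }\Hw(\g)\otimes_{I(\g)}I^\circ
\xrightarrow{\ \res_L\ }\Hw(\fl)[\delta_L^{-1}]
\]
is the multiplication by a nonzero constant times $\delta_L$.
\end{lemma}

\begin{proof}
We ignore nonzero constants. After the base change, the part of $X$ over the diagonal is
\[
G\times^P(\fp^3\times(\fl^\circ+\fn))=G\times^L(\fp^3\times\fl^\circ),
\]
and $p$ is its closed embedding into $G\times^L(\g^3\times\fl^\circ)$. The Jacobian of
$G\times^P\fp\to\g$ at $(1,\phi)$ is $\epsilon(\phi)$. Hence $\Ind_L(\alpha)$ is the image of
the local cohomology class
\[
\epsilon^{-1}\,\alpha\wedge\Big[\frac{\nu}{y_1\cdots y_{3n}}\Big]
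=\epsilon^{2}\,\alpha\wedge\Big[\frac{\nu}{v_1\cdots v_{3n}}\Big],
\qquad v_j:=\iota_\phi\,dy_j .
\]
The equality holds because the $v_j$ are obtained from the $y_j$ by a matrix of determinant
$\epsilon^3$.

By the proof of Lemma~\ref{loc}, the pullback of the cocycle $\alpha$ to
$\fp^3\times\fl^\circ$ is cohomologous to the restriction of a cocycle $\beta$ on
$\g^3\times\fl^\circ$ with $\res_L[\beta]=[\alpha]$. Compute local cohomology by the extended
\v Cech complex of the $v_j$, with odd generators $\eta_j$ and differential $\sum\eta_j$. Then
\[
\beta\wedge\prod_j\,(1-v_j^{-1}dy_j\,\eta_j)
\]
is a cocycle for the total differential. Its top component is
$\pm\beta\wedge\nu/v_1\cdots v_{3n}$, and its component of \v Cech degree $0$ is $\beta$.
Thus $\Ind_L[\alpha]=\epsilon^2[\beta]$, as required.
\end{proof}

We rescale $\Ind_L$ so that the constant is $1$.

\subsection{Reduction to cuspidal classes}
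We have $K_\fl=K_{\z_L}\otimes K_{\fl'}$, and $K_{\z_L}$ has zero differential. Put
\[
C_L:=K_{\z_L}\otimes B_{\fl'}\ \subset\ \Hw(\fl).
\]
We shall argue by induction, using the following hypothesis on $\g$:
\begin{equation}\tag{H}
\text{$B_{\fl'}$ is concentrated in degree $0$ for every Levi subgroup $L\ne G$.}
\end{equation}
It is inherited by Levi subalgebras and by their derived algebras. By Lemma~\ref{trivial},
it implies that, for $L\neq G$, the algebra $\cO(\fl^4)^L$ acts on $C_L$ through
$\cO(\z_L^4)$, over which $C_L$ is finite free. Let $Z_L$ be the image of the finite map
$\z_L^4\to\g^4\git G$. Then $C_L^{\W_L}$ is a Cohen-Macaulay $\cR$-module of dimension
$4k_L$, supported on $Z_L$. Note that $Z_L$ determines $L$ up to conjugacy.

\begin{proposition}\label{dec}
Assume \textup{(H)}. Then the maps $\Ind_L$ give an isomorphism
\[
\bigoplus_{[L]}\ C_L^{\W_L}\ \xrightarrow{\ \sim\ }\ \Hw(\g).
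\]
\end{proposition}

\begin{proof}
We may assume that $\g$ is semisimple and that the proposition holds for all proper Levi
subalgebras. Write $F_k$ for the largest submodule of dimension at most $4k$, and put
$\gr_k=F_k\Hw(\g)/F_{k-1}\Hw(\g)$. For $L\ne G$, we know by induction that all associated
varieties of $\Hw(\fl)$ have dimension at least $4k_L$ and that $F_{k_L}\Hw(\fl)=C_L$. These
dimensions may be computed over $\cR$, by Lemma~\ref{spin}. Since $\gr_0=B_\g=C_G$, it
suffices to show that
\[
\Theta:\ A:=\bigoplus_{k_L=k}C_L^{\W_L}\to\gr_k
\]
is bijective for each $k>0$.

\emph{Step 1: every associated variety $Z$ of $\Hw(\g)$ is one of the $Z_L$.}
By Lemma~\ref{spin}, $Z$ is $\SL_4$-stable and lies in some $Z_L$. Take $k_L$ minimal; we may
assume $L\neq G$. Then $Z$ contains the image of a quadruple in $\z_L^4$ with centralizer
$\fl$. Moving it by $\SL_4$, we can arrange that its last entry lies in $\fl^\circ$. By
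Lemma~\ref{loc}, $\Hw(\fl)$ then has an associated variety of dimension $\dim Z$. So
$\dim Z\ge4k_L$ and $Z=Z_L$.

\emph{Step 2: restriction is injective on $\gr_k$.}
For $k_L=k$, the map $\res_L$ sends $F_k\Hw(\g)$ to $C_L^{\W_L}$ and kills $F_{k-1}\Hw(\g)$.
We obtain a map $r:\gr_k\to A$. By Lemma~\ref{loc}, its kernel vanishes at the generic point of
each $Z_L$ with $k_L=k$. By Step~1, the kernel is zero.

\emph{Step 3: for $u\in C_L$ and $k_L=k$, we have}
\begin{equation}\label{mackey}
r(\Ind_Lu)=\delta_L\sum_{w\in\W_L}wu\ \in\ C_L^{\W_L}.
\end{equation}
The other components of the left-hand side vanish, since $\Ind_Lu$ is supported on $Z_L$.
Let $\mathbb F=\C(\z_L)$ be the field of rational functions of $\phi\in\z_L$. The image of
$I(\g)$ generates the subfield $\mathbb F^{\W_L}$, over which $\mathbb F$ is Galois with group
$\W_L$. The operator $\res_L\Ind_L$ on $C_L\otimes_{\cO(\z_L)}\mathbb F$ is linear over this
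subfield, so it is uniquely of the form $\sum_w a_w\circ w$ with $\mathbb F$-linear $a_w$. By
Lemma~\ref{euler}, $a_1=\delta_L$. Since the image of the operator is fixed by $\W_L$, we
get $a_w=wa_1w^{-1}=\delta_L$. This proves \eqref{mackey}. Together with Step~2, it shows that
$\Theta$ is injective and that its image contains the image of every $\Ind_L(C_L)$ with $k_L=k$.

\emph{Step 4: $\Theta$ is surjective.}
Let $T$ be the cokernel. For $k_L=k$, the base change to $I^\circ$ turns $F_k\Hw(\g)$ into
$C_L[\delta_L^{-1}]$. By Lemma~\ref{euler} and Step~3, it therefore kills $T$. Since $\Theta$ is
$\SL_4$-equivariant, it follows that $T$ vanishes at the image of every quadruple in $\z_L^4$
with centralizer $\fl$. The remaining quadruples have codimension at least $4$ in $\z_L^4$, so
$\dim T\le4k-4$. As $A$ is Cohen-Macaulay of dimension $4k$, this gives $\Ext^1_\cR(T,A)=0$.
Thus $T$ embeds in $\gr_k$. But $\gr_k$ has no nonzero submodule of dimension at most $4k-4$.
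\end{proof}

\section{The main theorem}\label{S4}

\subsection{Cuspidal classes}
The following proposition is proved in Appendix~\ref{App}.

\begin{proposition}\label{lift}
Let $\g$ be semisimple and satisfy \textup{(H)}. Then, for every $f$ as in
Section~\ref{model}, each element of $B_\g$ is the value at $t=0$ of a class in
$\HH^\bullet(K_{\g,t})$.
\end{proposition}

It allows us to deform Proposition~\ref{dec}.

\begin{proposition}\label{family}
Assume \textup{(H)}. For every three-dimensional unimodular $\mfa$, there is an isomorphism
\begin{equation}\label{fam}
\bigoplus_{[L]}\ \big(\Hw^\bullet(\mfa,\z_L)\otimes B_{\fl'}\big)^{\W_L}\
\xrightarrow{\ \sim\ }\ \Hw^\bullet(\mfa,\g).
\end{equation}
If $\g$ is semisimple, its restriction to the summand $B_\g$ commutes with automorphisms.
\end{proposition}

\begin{proof}
By Proposition~\ref{lift}, there are linear maps lifting $B_{\fl'}$ to cocycles of
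$K_{\fl',t}$. We may take them to preserve degree and weight. Automorphisms of $\fl'$ act
through a finite group, so after averaging the lifts are equivariant. Consider the morphism
\[
\bigoplus_{[L]}\ (K_{\z_L,t}\otimes B_{\fl'})^{\W_L}\ \to\ \bigoplus_{[L]}K_{\fl,t}\
\xrightarrow{\ \Ind\ }\ K_{\g,t}
\]
in the derived category of weight-graded $\C[t]$-modules. Modulo $t$, it is an isomorphism by
Proposition~\ref{dec}. Hence $t$ acts bijectively on the cohomology of its cone. In each degree
the weights of this cohomology are bounded below, so the cone is acyclic. The source and the
target are complexes of free $\C[t]$-modules, and we may set $t=1$.
\end{proof}

\begin{theorem}\label{cusp}
For every semisimple $\g$, the space $B_\g$ is concentrated in degree $0$, and
$B_\g\cong\C[\Dist(\g)]$ as a representation of the automorphism group. In particular,
\textup{(H)} always holds.
\end{theorem}

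\begin{proof}
We first recall the Bala-Carter correspondence. Given $\rho$, let $L$ be the centralizer of
$\ft_\rho$ in $G$. Then $\z_L=\ft_\rho$, and $\rho$ defines an element of $\Dist(\fl')$ whose
stabilizer in $\W_L$ is $\W_\rho$. This is a bijection between the classes $[\rho]$ and the
conjugacy classes of pairs consisting of a Levi subgroup $L$ and an element of $\Dist(\fl')$.
Consequently,
\begin{equation}\label{BC}
\big(\Hw(\mfa,\z_L)\otimes\C[\Dist(\fl')]\big)^{\W_L}=
\bigoplus_{[\rho]\mapsto[L]}\Hw(\mfa,\ft_\rho)^{\W_\rho}.
\end{equation}

We now use induction on $\dim\g$, the case $\g=0$ being clear. By the induction hypothesis,
(H) holds for $\g$, and we may apply Proposition~\ref{family} with $\mfa=\sll_2$. By
\eqref{BC}, the terms of \eqref{fam} with $L\ne G$ have the same graded dimension as the terms
of Lemma~\ref{sl2} with $\g_\rho\ne0$. All these dimensions are finite. Cancelling them, we find
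that $B_\g$ lies in degree $0$ and has dimension $|\Dist(\g)|$. The equivariant injection
$B_\g\to\Hw^0(\sll_2,\g)=\C[\Dist(\g)]$ is therefore bijective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
The isomorphism \eqref{main} follows from \eqref{fam}, Theorem~\ref{cusp} and \eqref{BC}. For
abelian $\mfa$, it is given by Proposition~\ref{dec}. It is $\cR$-linear and
$\SL_4$-equivariant because the maps $\Ind_L$ are, and because both structures are trivial on
$B_{\fl'}$ by Lemma~\ref{trivial}.
\end{proof}

\subsection{Nilpotent support}\label{nilp}
Let $\mfa=\C^3$. The local cohomology of $\cO(\g)$ at $\phi=0$ is
$\Sym(\g)\otimes\det\g\,[-D]$. Identify $\Sym(\g)$ with the polynomials in $\tau$, and
identify forms with polynomials in $x_i,\xi_i$ by contraction with the volume form. This gives
\begin{equation}\label{origin}
R\Gamma_{\{\phi=0\}}\,\cM_\g\,[2D]\ \simeq\ R .
\end{equation}
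Thus representation homology is the cohomology of $\omega$ with supports in $\phi=0$. We define
\[
\Hn^\bullet(\mfa,\g):=\HH^\bullet\big(R\Gamma_{\{\phi\ \mathrm{nilpotent}\}}\,\cM_\g\,[2D]\big)^G
=\HH^\bullet(R\Gamma_{I_+}K_\g),
\]
where $I_+\subset I(\g)$ is the augmentation ideal. Enlarging supports gives the natural map
of the Introduction.

\begin{proof}[Proof of Theorem~\ref{thB}]
Consider the spectral sequence $\HH^k_{I_+}(\Hw(\g))\Rightarrow\Hn(\mfa,\g)$. The summand of
$\rho$ in \eqref{main} has local cohomology only for $k=\dim\ft_\rho$. By \eqref{origin} for
$\ft_\rho$, this cohomology is $\HH_{-\bullet}(\mfa,\ft_\rho)^{\W_\rho}$. So each entry of the
$k$-th column is a Cohen-Macaulay $\cO(\g^3)^G$-module of dimension $3k$. Both $\Hom$ and
$\Ext^1$ from such an entry to an entry with larger $k$ vanish, since the dimensions differ by
at least $3$. Hence all differentials vanish and all extensions split. This gives the stated
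isomorphism.

Let $\alpha$ be the component $\rho=0$ of the natural map. Consider the open set of commuting
triples whose semisimple part is centralized only by a Cartan subalgebra. Such a triple $x$ lies
in that subalgebra, say $\h$, and $\HH^\bullet(\mfa,\g/\h)=0$. Over this set, the stack
$[\DRep_\g(\mfa)/G]$ therefore coincides with $[\DRep_\h(\mfa)/N_G(\h)]$, and $\Phi_\g(\mfa)$ is
an isomorphism. A nilpotent $\phi$ commuting with $x$ is zero, so $\alpha$ is an isomorphism
there too, by Lemma~\ref{spin}. The complement of this set has codimension at least $3$ in
$\h^3$. Thus $\Phi_\g(\mfa)\circ\alpha^{-1}$ extends to an automorphism $\beta$ of
$\HH_\bullet(\mfa,\h)^\W$. We have $\Phi_\g(\mfa)=\beta\alpha$, since the target has no sections
supported on the complement. It remains to modify the isomorphism by $\beta$.
\end{proof}

\subsection{Examples}
For $\g=\gl_n$, the classes $[\rho]$ are the partitions of $n$. The space $\ft_\rho$ has one
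coordinate for each part, and $\W_\rho$ permutes equal parts. With a formal variable $q$,
Theorem~\ref{thA} reads
\[
\bigoplus_{n\ge0}\Hw(\mfa,\gl_n)\,q^n\ \cong\
\Sym\Big(\bigoplus_{m\ge1}\Hw(\mfa,\gl_1)\,q^m\Big).
\]
The Cartan term alone would give only the generators with $m=1$. In types $G_2$, $F_4$, $E_6$,
$E_7$, $E_8$, the dimension of $B_\g$ is $2$, $4$, $3$, $6$, $11$, respectively.

\section{Local systems on the three-torus}\label{S5}

We have $\Loc_G(T^3)=[Y_G/G]$, where $Y_G$ is the derived affine scheme of based local systems.
Its truncation is $\Hom(\Z^3,G)$. Put $M_G=\Hom(\Z^3,G)\git G$ and
$\Hw(G)=\HH^\bullet(\Loc_G(T^3),\omega)$. The points of $M_G$ are the classes of commuting
semisimple triples $s$; we denote the centralizer of $s$ by $G_s$. Each $\Hw^c(G)$ is a finite
$\cO(M_G)$-module. In this section, statements about modules are understood degree by degree,
and $F_k$ denotes the largest submodule of dimension at most $3k$.

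\subsection{Local structure}
\begin{lemma}\label{local}
The completion of $\Hw(G)$ at $[s]$ is isomorphic to that of $\Hw(\g_s)^{G_s}$ at the origin of
$\g_s^3\git G_s$. The module $\gr^F_k\Hw(G)$ is Cohen-Macaulay of pure dimension $3k$, and the
filtration $F$ splits.
\end{lemma}

\begin{proof}
Since $\HH^\bullet(\Z^3,\g/\g_s)=0$, the stacks $\Loc_G(T^3)$ and $\Loc_{G_s}(T^3)$ have the
same formal completion along the closed point $BG_s$ given by $s$. The triple $s$ is central in
$G_s$, so we may translate it to the trivial local system. The deformations of the latter are
governed by the $G_s$-equivariant DG Lie algebra $\wedge(\C^3)^*\otimes\g_s$, because
$\wedge(\C^3)^*$ is a model of $T^3$. Thus $x\mapsto s\exp x$ identifies our completion with that
of $[\DRep_{\g_s}(\C^3)/G_s]$ at the origin (cf.\ \cite{Ka}).

For an equivariant coherent sheaf on an affine $G$-scheme, the completion of the module of
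invariants at a point of the quotient is the limit of the invariants on the infinitesimal
neighborhoods of the closed orbit \cite{Lu,AHR}. Applying this to the cohomology sheaves of
$\omega$, we get the first claim. The other claims hold for $\Hw(\g_s)$ by Theorem~\ref{thA},
and they pass to invariants of the finite group $\pi_0(G_s)$. They can be checked on
completions, as $M_G$ is affine and $\Ext^1$ commutes with flat base change.
\end{proof}

\begin{lemma}\label{lowest}
Let $L$ be a Levi subgroup and $k=k_L$. Then $F_{k-1}\Hw(L)=0$, and there is a
$\W_L$-equivariant isomorphism
\[
\mathcal C_L:=F_k\Hw(L)\ \cong\ \Omega^\bullet(\cA_L)\otimes\cO(\z_L)\,[2k].
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{local}, $F_{k-1}\Hw(L)=0$, and $\mathcal C_L$ is supported at those $s$ whose image
$\bar s$ in the adjoint group $\bar L$ has a semisimple centralizer $\fk\subset\fl'$. There are
finitely many classes of triples in $\bar L$ with semisimple centralizer, since they form the
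support of $F_0\Hw^0(\bar L)$. Fix one of them, $\bar s$. Let $H$ be its stabilizer in $L$, and let
$S$ be the variety of its lifts to commuting triples in $L$. Then $S$ is empty or a torsor under
$Z(L)^3$, and $H$ acts on it through a finite group of translations. The part of $\cA_L$ over
$[\bar s]$ is $(S\times\Dist(\fk))/H$. This justifies the description of $\cA_L$ in the
Introduction.

Let $T=L/[L,L]$. The isogeny $L\to T\times\bar L$ induces a finite \'etale map
$Y_L\to Y_T\times Y_{\bar L}$. The completion of $Y_{\bar L}$ along the orbit of $\bar s$ is
$L\times^H\hat Y$, where $\hat Y$ is the completion of $\DRep_\fk(\C^3)$ at the origin. An \'etale
cover is determined by its restriction to the reduced subscheme. So the corresponding completion
of $Y_L$ is $L\times^H(Y_S\times\hat Y)$, where $Y_S\to Y_T$ is the \'etale cover with truncation
$S\to T^3$. As in Lemma~\ref{omega}, we have $\Hw(T)=\Omega^\bullet(T^3)\otimes\cO(\z_L)[2k]$.
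Hence the completion of $\Hw(L)$ along the fiber over $[\bar s]$ is that of
\[
\big(\Omega^\bullet(S)\otimes\cO(\z_L)\otimes\Hw(\fk)\big)^H\,[2k].
\]
Its submodule $F_k$ is obtained by replacing $\Hw(\fk)$ with $B_\fk\cong\C[\Dist(\fk)]$. This
gives the formula, because $S\times\Dist(\fk)\to(S\times\Dist(\fk))/H$ is \'etale. Finally, we fix
the isomorphism of Theorem~\ref{cusp} once for each isometry class of semisimple Lie algebras.
All the identifications above are then natural, and so they commute with $N_G(L)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thC}}
Let $M_L^\circ\subset M_L$ be the set of classes $[s]$ with $G_s\subset L$. At such a point, the
map $\Loc_L(T^3)\to\Loc_G(T^3)$ is \'etale and preserves the stabilizer, and the image point is
closed. By Luna's fundamental lemma \cite{Lu,AHR}, $M_L^\circ$ is open, the map
$M_L^\circ\to M_G$ is \'etale, and the pullback of $\Hw(G)$ to $M_L^\circ$ is the restriction of
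$\Hw(L)$. The group $\W_L$ acts freely on $M_L^\circ$.

We claim that the preimage $\cA_L^\circ$ of $M_L^\circ$ has complement of codimension at least $3$
in $\cA_L$. Let $Z$ be the connected center of $L$. Decompose a faithful representation of $G$ into
joint eigenspaces of $s$ and $Z$, with eigenvalues $\sigma\in(\C^*)^3$ and characters $\chi$ of $Z$.
Suppose that $z\in Z^3$ satisfies $\sigma\chi(z)\ne\sigma'\chi'(z)$ whenever $\chi\ne\chi'$. Then
the centralizer of $sz$ commutes with $Z$, and so it lies in $L$. Each of these finitely many
conditions fails in codimension $3$, which proves the claim.

By Lemma~\ref{lowest} and the claim, sections of $\mathcal C_L$ over $M_L^\circ$ extend uniquely
to $M_L$. Pulling back to the $M_L^\circ$ therefore defines a map
\begin{equation}\label{global}
\gr^F_k\Hw(G)\ \to\ \bigoplus_{k_L=k}\mathcal C_L^{\W_L}.
\end{equation}
The maps $M_L\to M_G$ are finite \cite{Vi}, so both sides are Cohen-Macaulay of pure dimension
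$3k$. It is thus enough to show that \eqref{global} is an isomorphism at every point $[s]$ outside
the images of the sets $\cA_L\setminus\cA_L^\circ$ with $k_L=k$.

If $[s]$ is in the support of the left-hand side, then by Lemma~\ref{local} the Lie algebra $\g_s$
has a Levi subalgebra with $k$-dimensional center $\z$. Let $L$ be the centralizer of $\z$ in $G$.
Then $s\in L^3$, and $\z_L=\z$ is the center of $\fl_s$, so $s$ lies in the support of
$\mathcal C_L$. We may therefore assume that $[s]$ is the image of a point in the support of some
$\mathcal C_L$ with $k_L=k$. By the choice of $[s]$, every such point lies in $M_L^\circ$, and so
$\z_L$ is the center of $\g_s$. It follows that $L$ is unique up to conjugacy and that these
points form a single free $\W_L$-orbit. The completion of the right-hand side at $[s]$ is then the
completion of $\mathcal C_L$ at one of them. Since $M_L^\circ\to M_G$ is \'etale, \eqref{global}
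identifies it with the completion of the left-hand side.

Thus \eqref{global} is an isomorphism, and the theorem follows from Lemmas~\ref{local}
and~\ref{lowest}. \qed

\medskip
For example, if $G=\SL_2$, then $\cA_G$ consists of the eight central triples, and
\[
\HH^\bullet(\Loc_{\SL_2}(T^3),\omega)\ \cong\
\C^8\ \oplus\ \big(\Omega^\bullet((\C^*)^3)\otimes\C[\phi]\big)^{\Z/2}\,[2].
\]

\appendix
\section{Hodge modules and the lifting of cuspidal classes}\label{App}

In this appendix, we prove Proposition~\ref{lift}. We split the complex $K_{\g,t}$, in a range of
degrees, into shifts of self-dual complexes concentrated in degrees $\le0$. We then show that
cuspidal classes occur only in degree $0$ of these summands, where there is no obstruction to
lifting.

\subsection{A lemma on self-dual complexes}
Let $\A$ be an affine space, and let $\mathbb D=R\Hom(-,\omega_\A)$ be the Grothendieck duality,
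where $\omega_\A=\Omega^{\dim\A}[\dim\A]$. We call a finite $\cO(\A)$-module \emph{good} if the
graded pieces of its filtration by dimension of support are Cohen-Macaulay and occur only in
dimensions divisible by $3$. This filtration is functorial, so finite sums and direct summands of
good modules are good.

\begin{lemma}\label{selfdual}
Let $\Psi$ be a bounded complex with good cohomology modules, concentrated in degrees $\le0$, such
that $\mathbb D\Psi\cong\Psi$. Then $\HH^q(\Psi)$ has no nonzero submodule of finite length for
$q<0$.
\end{lemma}

\begin{proof}
Consider the spectral sequence
\[
E_2^{-k,q}=\Ext^{-k}(\HH^{-q}(\Psi),\omega_\A)\ \Rightarrow\ \HH^{q-k}(\mathbb D\Psi).
\]
Since $\HH^{-q}(\Psi)$ is good, $E_2^{-k,q}$ is the dual of its graded piece of dimension $k$. It is
Cohen-Macaulay of pure dimension $k$, and it vanishes unless $3\mid k$. The differentials
decrease $k$.

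Suppose that some differential is nonzero. Localize at a generic point, of dimension $e$, of the
union of the supports of the images of all differentials. These images now have finite length. A
submodule of $E_2^{-k,q}$ with $k>e$ has no nonzero submodule of finite length. By induction on the
page, every nonzero differential therefore ends in the column $k=e$, and so starts in a column
$k\ge e+3$. Thus, for $k>e$, the term $E_\infty^{-k,q}$ is a submodule of finite colength in
$E_2^{-k,q}$. It follows that the filtration of the abutment is the filtration by dimension. For
some $k\ge e+3$ this submodule is proper, so it has depth $1$ and is not Cohen-Macaulay. This is
impossible, since the cohomology of $\mathbb D\Psi\cong\Psi$ is good.

Hence the spectral sequence degenerates. Its column $k=0$ shows that the finite-length parts of
$\HH^q(\Psi)$ and $\HH^{-q}(\Psi)$ are dual to each other. For $q<0$, the latter is zero.
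\end{proof}

\subsection{Recollections on Hodge modules}
Let $\cN$ be a polarizable pure Hodge module on a smooth variety $V$. The associated graded of its
filtered right $\mathcal D$-module is a coherent sheaf $\gr\cN$ on $T^*V$, whose grading we forget.
We use two results of Saito \cite{Sa}, the second combined with Laumon's formula \cite{La}; see
\cite[Section~2]{PS} for an account.
\begin{enumerate}
\item[(S1)] $R\mathcal Hom(\gr\cN,\pi^*\Omega_V^{\dim V})[\dim V]\cong\gr\cN$, where
$\pi:T^*V\to V$ is the projection.
\item[(S2)] Let $g:V\to V'$ be a projective morphism of smooth varieties. Then the
$\mathcal H^jg_*\cN$ are polarizable pure Hodge modules. The derived pullback of $\gr\cN$ to
$V\times_{V'}T^*V'$, pushed forward to $T^*V'$, is isomorphic to
$\bigoplus_j\gr(\mathcal H^jg_*\cN)[-j]$.
\end{enumerate}

Let $h_t$ be a function on $V$ depending polynomially on $t$. Denote by $\Psi_t(\cN)$ the derived
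pullback of $\gr\cN$ along $dh_t:V\times\A^1\to T^*V$, and by $\Psi_0(\cN)$ its derived restriction
to $t=0$. These complexes have the following properties.
\begin{enumerate}
\item[(a)] They lie in degrees $[-\dim V,0]$, and they are self-dual relative to $\A^1$, by (S1).
\item[(b)] If $h_t$ is pulled back from $V'$, then
$Rg_*\Psi_t(\cN)\cong\bigoplus_j\Psi_t(\mathcal H^jg_*\cN)[-j]$, by (S2) and base change.
\item[(c)] If $\cN$ is the constant Hodge module of a smooth closed subvariety $U\subset V$, then
$\Psi_t(\cN)=(\Omega_U^\bullet\otimes\C[t],\,dh_t\wedge)[\dim U]$. For $U=V$ this comes from the
Koszul resolution of the zero section, and the general case follows from (b).
\item[(d)] For a closed subset $Z\subset V$, the complex $R\Gamma_Z\Psi_t(\cN)$ lies in degrees
$\ge-\dim Z$, and likewise for $\Psi_0$. Indeed, by (a) it is $R\mathcal Hom$ from a complex in
degrees $\le0$ to $R\Gamma_Z\,\omega_V\otimes\C[t]$, and the latter lies in degrees $\ge-\dim Z$.
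\end{enumerate}

\subsection{Proof of Proposition~\ref{lift}}
We may take $G$ adjoint. Embed $\g^3\git G$ as a closed subvariety of an affine space $\A$, and
extend $W+tf$ to a polynomial function $h_t$ on $\A$. By Proposition~\ref{dec}, each $\Hw^c(\g)$ is
a good $\cO(\A)$-module. Indeed, $B_\g$ has finite length, and for $L\ne G$ each graded piece of
$C_L^{\W_L}$ is a direct summand of a finite free $\cO(\z_L^3)$-module.

Let $q$ be a large integer and $E=(\g^D\oplus\C)^q$. Let $\tilde G=G\times\mathbb G_m$ act on
$\g^3\times E$, with $\mathbb G_m$ scaling $E$. Let $E^\circ$ be the set of points at least one of
whose $q$ components consists of a basis of $\g$ and a nonzero scalar. Its complement has
codimension $q$. The variety
\[
\bar U=\mathrm{Proj}\ \cO(\g^3\times E)^G
\]
is projective over $\A$. The points of $\g^3\times E^\circ$ are stable and have trivial stabilizers
in $\tilde G$. So $\g^3\times E^\circ$ is a principal $\tilde G$-bundle over a smooth open subset
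$U\subset\bar U$, and $Z=\bar U\setminus U$ has codimension at least $q-D-1$. We compute
\begin{equation}\label{twisted}
R\Gamma\big(U,(\Omega_U^\bullet\otimes\C[t],\,dh_t\wedge)\big)
\end{equation}
in two ways.

First, the pullback of $\Omega^p_U$ to the principal bundle is resolved by the Koszul complex
\[
\Omega^p\to\Omega^{p-1}\otimes\tilde\g^*\to\cdots\to\cO\otimes\Sym^p\tilde\g^* .
\]
Hence \eqref{twisted} is the invariant part of the derived sections of
$(\Omega^\bullet\otimes\cO(\tilde\g)\otimes\C[t],\,dh_t\wedge{}+\iota)$ over $\g^3\times E^\circ$. In
degrees less than $q-1$, we may replace $E^\circ$ by $E$. The $\mathbb G_m$-invariant forms on $E$
are the constants, so we are left with $K_{\g,t}[-2D]\otimes\C[u]$, where $u$ has degree $2$.

Second, embed $\bar U$ in $V=\A\times\mathbb P^N$, and let $\cN$ be its intersection cohomology
Hodge module. By (c) and (d), the complex \eqref{twisted} agrees with
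$R\Gamma(V,\Psi_t(\cN))[-\dim U]$ in degrees less than $\mathrm{codim}\,Z-1$. We apply (b) to the
projection $V\to\A$.

The conclusion is as follows. For any $c_0$, if $q$ is large enough, there are finitely many
polarizable pure Hodge modules $\cN_j$ on $\A$ and $\cO(\A)$-linear isomorphisms
\begin{equation}\label{split}
\HH^c(K_{\g,t}\otimes\C[u])\ \cong\ \bigoplus_j\HH^{c-j}(\Psi_t(\cN_j)),\qquad c\le c_0 .
\end{equation}
The same holds at $t=0$, compatibly with the specialization maps.

Let $b\in B_\g$ have degree $c$, and take $c_0=c+\dim\A$. At $t=0$, write $b\otimes1=\sum b_j$ with
$b_j\in\HH^{c-j}(\Psi_0(\cN_j))$. Each $b_j$ generates a module of finite length. If $b_j\ne0$, then
$c\le j\le c_0$ by (a). In that case all cohomology modules of $\Psi_0(\cN_j)$ occur as summands in
\eqref{split} at $t=0$, and so they are good. By Lemma~\ref{selfdual}, we must have $j=c$. Thus
$b\otimes1$ lies in $\HH^0(\Psi_0(\cN_c))$.

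Since $\HH^1(\Psi_t(\cN_c))=0$, the map $\HH^0(\Psi_t(\cN_c))\to\HH^0(\Psi_0(\cN_c))$ is surjective.
Hence $b\otimes1$ lifts to $\HH^c(K_{\g,t}\otimes\C[u])$. The coefficient of $u^0$ is the required
lift of $b$. \qed

\end{document}
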